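\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Id{Id}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\m}{\mathfrak}
\newcommand{\bt}{\boxtimes}

\begin{document}
\title[Linearity of small cancellation products]{On the (integral) linearity of small cancellation products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small cancellation products are the quotients of free products $P_1*\cdots*P_k$ by finitely many relators satisfying the condition $C'(1/6)$.

They are known to be residually finite when the factors are, and to be linear when the factors are virtually compact special. The latter assumption rules out factors such as $\SL_3(\Z)$ or the Heisenberg group.

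We prove that a small cancellation product of finitely generated groups is linear over $\Z$ (resp. in characteristic zero) if and only if its factors are. The representations resemble those of Lawrence and Krammer: they are built from rank one perturbations, and their faithfulness comes from positivity. The same method shows that graph products of finitely many $\Z$-linear groups are $\Z$-linear.
\end{abstract}
\maketitle

\section*{Introduction}

In 1940, Nisnevich showed that the free product of two linear groups of the same characteristic is linear \cite{N} (see also \cite{Sha}). The analogous statement over $\Z$ is a recent theorem of Danciger, Gu\'eritaud and Kassel \cite[Cor.~1.10]{DGK}. In another direction, the work of Wise, Haglund and Agol implies that a finitely presented $C'(1/6)$ group is linear over $\Z$ \cite{W1,HW1,A}.

\medskip

Both kinds of groups are instances of \emph{small cancellation products}, the quotients $G$ of a free product $P_1*\cdots*P_k$ by a finite $C'(1/6)$ set of relators (see subsection \ref{scp}). The factors embed in $G$, and several of their properties are inherited by $G$. This holds for cocompact cubulation by Martin and Steenbock \cite{MS}, for residual finiteness by Einstein, Groves and Ng \cite{EG,EN}, and for virtual compact specialness by Oreg\'on-Reyes \cite{OR}.

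The last result gives the linearity of $G$ for virtually compact special factors. It does not apply when a factor is an infinite Kazhdan group or has a distorted cyclic subgroup. To my knowledge, it was open whether linearity itself passes from the factors to $G$. Recent linearity theorems for doubles, tubular groups and graph manifold groups \cite{DT,W2,W3,WY} start from a splitting with well understood edge groups, which is not given here. Moreover, residual finiteness is no guarantee of linearity: there are residually finite doubles of $\SL_3(\Z)$ which are not linear \cite{DT}.

\medskip

We answer this question positively. Theorem \ref{main} states that \emph{a small cancellation product of finitely generated $\Z$-linear groups is $\Z$-linear}, and that the same holds for linearity in characteristic zero. On the way, we show that a graph product of finitely many $\Z$-linear groups is $\Z$-linear (corollary \ref{graph}). This extends the theorem of \cite{DGK} on free products; the version over $\mathbb C$ is due to Berlai and de la Nuez Gonz\'alez \cite{BN}.

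\medskip

The method resembles Castella's treatment \cite{Ca} of the Lawrence-Krammer representations of \cite{K,CW,Di,P}. There, a generator acts by $\varphi_i+f_i\bt e_i$, where the linear forms $f_i$ are parameters. Faithfulness follows from H\'ee's criterion \cite{H}, in which positivity allows one to read off the first letters of a word. Castella observes that positivity survives summation over the orbits of a symmetry group, because no cancellation can occur.

Here we attach an operator $\Id+f_h\bt e_h$ to each wall $h$ of a polygonal complex on which $G$ acts. The forms $f_h$ are obtained by summing squared norms of matrix cocycles over a finite set of translates. Each cocycle detects only a small part of $G$, and the sum retains what each of them detects. The passage from walls to reflections is that of Haglund and Wise \cite{HW1}, and the positivity of such reflections goes back to Tits and Vinberg \cite{V}. The use of a matrix coefficient to detect a subgroup appears in \cite{DT,W2}.

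Most of the work lies in the construction of the cocycles. We extend a representation of a finite index subgroup of a factor to a finite index subgroup of $G$, by writing the obstructions as products of commutators and absorbing those at crossings of walls.

\medskip

Here is the plan. Section \ref{prelim} collects known facts on walls and small cancellation. In section \ref{reps} we define the representations, prove the faithfulness criterion and apply it to graph products. Section \ref{galleries} contains the geometric lemmas. In section \ref{cocycles} we construct the cocycles and prove the main theorem.

\section{Preliminaries}\label{prelim}

\subsection{Notations and conventions}\mbox{}\medskip

We treat two cases together. In the first, $\m R_0=\m R=\Z$ and $x=1$. In the second, $\m R_0=\R$ and $\m R=\R[x]$, ordered by the sign of the leading coefficient. In both, $\m R$ is a totally ordered principal ideal domain, and $xa\geqslant1$ for every positive $a\in\m R_0$.

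We write $\|M\|^2$ for the sum of the squares of the entries of a matrix $M$. For a linear form $f$ and a vector $e$, we write $f\bt e$ for the map $v\mapsto f(v)e$.

A group is \emph{$\m R$-linear} if it embeds in some $\GL_n(\m R)$. By inducing representations, it is enough to check this on a finite index subgroup. A finitely generated group which is linear over a domain of characteristic zero is $\R$-linear, since a finitely generated field of characteristic zero embeds in $\mathbb C$.

\medskip

A \emph{space with walls} is a non-empty set with a collection $\HH$ of partitions into two non-empty \emph{half-spaces}, such that any two points are separated by finitely many of these partitions, called \emph{walls}. Two walls \emph{cross} if the four intersections of their half-spaces are non-empty. They \emph{osculate} if they have half-spaces $\m h\subsetneq\m h'$ with no half-space strictly in between.

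\subsection{Small cancellation products}\label{scp}\mbox{}\medskip

Let $F=P_1*\cdots*P_k$. Let $\mathcal R$ be a finite set of cyclically reduced words of $F$, closed under inversion and cyclic permutation of syllables. We assume the condition $C'(1/6)$ of \cite[Ch.~V.9]{LS}: every relator has more than six syllables, and every piece has less than one sixth of the syllable length of a relator in which it occurs. The \emph{small cancellation product} is $G=F/\langle\!\langle\mathcal R\rangle\!\rangle$. The factors embed in $G$ \cite[Cor.~V.9.4]{LS}.

Let $T$ be the Bass-Serre tree of the star of groups with trivial centre and with leaves $P_1,\dots,P_k$. In the graph $T/\langle\!\langle\mathcal R\rangle\!\rangle$, attach one polygon along each cycle coming from the axis of a conjugate of a relator. This gives a simply connected $C'(1/6)$ polygonal complex $X$ on which $G$ acts cocompactly (see \cite{MS,EN}). Edge stabilizers are trivial, and each edge lies in finitely many polygons. The \emph{cone vertices} are those above the leaves of the star; their stabilizers are the conjugates of the $P_i$.

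We subdivide every edge of $X$ into $24$ edges, and denote by $|R|$ the perimeter of a polygon $R$. Then $|R|$ is a multiple of $6$, and:
\begin{itemize}
\item[(X)] Polygons are embedded. If two distinct polygons $R$ and $R'$ meet, their intersection is a path, called a \emph{piece}, of length at most $|R|/6-4$.
\end{itemize}

Paths and distances are taken in the $1$-skeleton. A subcomplex is \emph{convex} if it contains every geodesic between two of its vertices. We say that a subpath of $\partial R$ has \emph{weight} $1$, $2$ or $3$ if its length divided by $|R|$ lies in $(\frac12,\frac23]$, $(\frac23,\frac56]$ or $(\frac56,1]$ respectively. We use Greendlinger's lemma in the following form.

\begin{lem}[{\cite[Thms.~V.4.3 and V.4.5]{LS}}]\label{green}
A non-trivial cyclically reduced closed path in $X$ either is the boundary of a polygon, or contains edge-disjoint subpaths of total weight at least $6$.
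\end{lem}

If the closed path is a concatenation of geodesics, then each of these subpaths has a corner in its interior, and a corner is interior to at most one of them.

\subsection{Walls}\mbox{}\medskip

In every polygon, join the midpoints of opposite edges by \emph{diameters}. Consider the graph whose vertices are all the midpoints of edges of $X$ and whose edges are the diameters. Its components are the \emph{walls} of $X$. An edge is \emph{dual} to the wall containing its midpoint. We use the following results of \cite[\S3]{W1} (see also \cite{MS}); the second expresses the embedding of hypercarriers.
\begin{itemize}
\item[(W1)] A wall is a tree, has at most one diameter in each polygon, and separates $X$ into two components, with each dual edge joining one to the other.
\item[(W2)] If two distinct polygons crossed by a wall meet, then they share an edge dual to that wall.
\end{itemize}
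The vertex set of $X$ is thus a space with walls. Two distinct walls cross if and only if they pass through a common polygon.

For a subtree $B$ of a wall, let $N(B)$ be the union of the edges whose midpoint is in $B$ and of the polygons having a diameter in $B$. We call $N(B)$ a \emph{gallery}, and these polygons the \emph{polygons of} the gallery. A single polygon is a gallery. The gallery $N(h)$ of a whole wall $h$ is its \emph{carrier}.

\subsection{Finite quotients of the factors}\label{filling}\mbox{}\medskip

Suppose that the $P_i$ are residually finite. Choose finite quotients $\bar P_i$ in which every non-trivial product of at most four syllables of relators lying in $P_i$ survives. Distinct syllables remain distinct and non-trivial, so we get a small cancellation product $\bar G$ of the $\bar P_i$, with complex $\bar X$.

Let $K$ be the kernel of $G\to\bar G$, and let $K_v$ be the stabilizer in $K$ of a vertex $v$. Then $\bar X=K\backslash X$, and $X\to\bar X$ is a covering away from the cone vertices. Call two edges at a vertex \emph{$j$-close} if they are joined by a chain of at most $j$ corners of polygons at that vertex. Our choice of the $\bar P_i$ gives:
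\begin{itemize}
\item[(D)] Distinct $4$-close edges have distinct images in $\bar X$.
\end{itemize}

The complex $\bar X$ is locally finite, and $\bar G$ acts on it properly and cocompactly. The group $\bar G$ is hyperbolic and cocompactly cubulated \cite{W1,MS}, hence virtually special \cite{A}.

\begin{lem}\label{connected}
Let $H_0,\dots,H_s$ be quasiconvex subgroups of $\bar G$, and let $Y_i$ be a subcomplex of $\bar X$ on which $H_i$ acts cocompactly. There is a torsion-free finite index subgroup $\Gamma$ of $\bar G$ such that, for all $i,j$ and all $\gamma\in\Gamma$,
$$Y_i\cap\gamma Y_j\neq\emptyset\ \Longrightarrow\ \gamma\in(\Gamma\cap H_i)(\Gamma\cap H_j).$$
\end{lem}
\begin{proof}
We use the theorem on virtually connected intersections (\cite[Thm.~4.25]{HW2}, \cite[Thm.~1.8]{She}). It states that, given finitely many based local isometries from compact cube complexes to a compact virtually special one, there is a finite cover in which the based elevations are embedded and have connected intersections.

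There is a finite set $S$ such that $Y_i\cap\gamma Y_j\ne\emptyset$ implies $\gamma\in H_iSH_j$. Let $C$ be a cocompact cubulation of $\bar G$, with base vertex $o$. By \cite{SW} there are convex $H_i$-cocompact subcomplexes $C_i$ containing $o$ and $So$. Then $\gamma\in H_iSH_j$ implies $C_i\cap\gamma C_j\ne\emptyset$.

Let $\Gamma_0$ be torsion-free of finite index in $\bar G$. Apply the theorem to the maps $(\Gamma_0\cap H_i)\backslash C_i\to\Gamma_0\backslash C$, and let $\Gamma\backslash C$ be the resulting cover. Suppose that $\gamma\in\Gamma$ and $z\in C_i\cap\gamma C_j$. Join the image of $z$ to the base point inside the intersection of the two elevations, and lift this path from $z$. It ends at some $\delta o\in C_i\cap\gamma C_j$ with $\delta\in\Gamma$. As the elevations are embedded, $\delta\in H_i$ and $\delta^{-1}\gamma\in H_j$.
\end{proof}

\section{Wall representations}\label{reps}

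In this section $G$ is any group acting on a space with walls, and $\HH$ is the set of walls.

\subsection{Definition}\mbox{}\medskip

The following notion plays the role of the LK-families of \cite{Ca}.

\begin{defi}\label{family}
A \emph{wall family} is a symmetric $G$-invariant map $f:\HH\times\HH\to\m R$ such that:
\begin{enumerate}
\item the functions $f(\cdot,h)$, $h\in\HH$, span a finitely generated $\m R$-module,
\item every value of $f$ is $-2$, $0$, or at least $2$,
\item $f(h,h)=-2$, and $f(h,h')=-2$ implies $f(h,\cdot)=f(h',\cdot)$,
\item $f(h,h')=0$ if $h$ and $h'$ cross.
\end{enumerate}
\end{defi}

Adjoin to $\HH$ a $G$-fixed symbol $*$, with $f(*,h)=f(h,*)=1$ for $h\in\HH$ and $f(*,*)=0$. For $h\in\HH\cup\{*\}$ put $e_h=f(\cdot,h)$. Let $V$ be the span of these functions on $\HH\cup\{*\}$, and let $f_h\in V^\star$ be the evaluation at $h$. The module $V$ is finitely generated and torsion-free, hence free. The group $G$ acts on it by $\varphi_g(e_h)=e_{gh}$. For $h\in\HH$, we set
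$$\psi_h=\Id+f_h\bt e_h.$$
This is an involution, and $\psi_h$ commutes with $\psi_{h'}$ when $h$ and $h'$ cross.

Given points $u$ and $u'$, order the walls that separate them by inclusion of the half-spaces containing $u$. Incomparable walls cross. Hence the product
$$\Psi(u,u')=\psi_{h_1}\cdots\psi_{h_m}$$
is the same for all the linear extensions $h_1,\dots,h_m$ of this order.

\begin{lem}
We have $\Psi(u_1,u_2)\Psi(u_2,u_3)=\Psi(u_1,u_3)$.
\end{lem}
\begin{proof}
Let $S_i$ be the set of walls separating $u_i$ from both other points. Let $\Psi_i$ be the product of the $\psi_h$, $h\in S_i$, ordered from $u_i$. The walls between $u_i$ and $u_j$ form the set $S_i\sqcup S_j$, in which $S_i$ is a lower set. So $\Psi(u_i,u_j)=\Psi_i\Psi_j^{-1}$.
\end{proof}

Moreover $\varphi_g\Psi(u,u')\varphi_g^{-1}=\Psi(gu,gu')$. So, for a base point $o$, the formula $\psi_g=\Psi(o,go)\varphi_g$ defines a representation of $G$. We call $\varphi\oplus\psi$ the \emph{wall representation} of $f$.

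\subsection{Faithfulness criterion}\mbox{}

\begin{thm}\label{criterion}
Assume that $f(h,h')\geqslant2$ whenever $h$ and $h'$ osculate. Then an element of the kernel of the wall representation preserves every half-space.
\end{thm}
\begin{proof}
If $\varphi_g=\psi_g=\Id$, then $\Psi(u,gu)=\Psi(u,o)\Psi(o,go)\Psi(go,gu)=\Id$ for every $u$. So it suffices to show that $\Psi(u,u')=\psi_{h_1}\cdots\psi_{h_m}$ is not the identity when $m\geqslant1$.

Put $v_i=\psi_{h_i}\cdots\psi_{h_1}(e_*)$. Let $D_i$ be the set of maximal elements of $\{h_1,\dots,h_i\}$; they cross pairwise. Call $h$ and $k$ \emph{twins} if $f(h,k)=-2$. Writing $y_h=f_h(v_i)$, we prove the following by induction on $i$:
\begin{itemize}
\item $y_k<0$ for every $k\in D_i$,
\item $z_h:=2y_h+\sum_{k\in D_i}f(h,k)y_k>0$ for every wall $h$ with no twin in $D_i$.
\end{itemize}
For $i=0$ we have $y_h=1$ for all $h$.

Assume the statement for $i$, and let $l=h_{i+1}$. A wall $k\in D_i$ which does not cross $l$ osculates with it, since a wall between them would contradict the maximality of $k$. So $l$ has no twin in $D_i$, which gives $z_l>0$ and $y_l>0$. It also follows that $D_{i+1}=\{l\}\cup D$, where $D=\{k\in D_i\mid f(k,l)=0\}$.

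The new values are $y'_h=y_h+f(h,l)y_l$. Thus $y'_l=-y_l<0$, and $y'_k=y_k<0$ for $k\in D$. If $h$ has no twin in $D_{i+1}$, then
$$z'_h=2y_h+f(h,l)y_l+\sum_{k\in D}f(h,k)y_k.$$
When $h$ has no twin in $D_i$ either, $z'_h\geqslant z_h>0$. Otherwise $h$ is a twin of some $k_0\in D_i\setminus D$. Then $y_h=y_{k_0}$, the last sum vanishes, and $f(h,l)=f(k_0,l)\geqslant2$. Hence $z'_h\geqslant2y_{k_0}+2y_l\geqslant z_l>0$. This completes the induction.

Finally $f_*(v_{i+1})=f_*(v_i)+y_l>f_*(v_i)$ at each step, so $v_m\neq e_*$.
\end{proof}

\subsection{Sums of cocycles}\mbox{}

\begin{defi}
A \emph{wall cocycle} for $G$ consists of a $G$-invariant set $\KK\subseteq\HH$ and a $G$-invariant map $d:\KK\times\KK\to\GL_n(\m R_0)$, such that $d(h,h')d(h',h'')=d(h,h'')$ for all $h,h',h''$, and $d(h,h')=1$ when $h$ and $h'$ cross. It \emph{detects} a pair $(h,h')$ if $h,h'\in\KK$ and $d(h,h')\ne1$.
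\end{defi}

\begin{pro}\label{sum}
Assume that there are finitely many orbits of walls, and that no wall crosses one of its translates. Assume that finitely many wall cocycles suffice to detect all the osculating pairs $(h,h')$ such that $h$ equals or crosses a translate of $h'$. Then $G$ has a representation in some $\GL_N(\m R)$ whose kernel preserves every half-space.
\end{pro}
\begin{proof}
Let $f_0(h,h')$ be $-2$ if $h$ is a translate of $h'$, be $0$ if $h$ crosses a translate of $h'$, and be $2$ otherwise. Denote the cocycles by $(\KK_\sigma,d_\sigma)$, and set
$$f(h,h')=f_0(h,h')+4x\sum_{\sigma\,:\,h,h'\in\KK_\sigma}\big(\|d_\sigma(h,h')-1\|^2+\|d_\sigma(h',h)-1\|^2\big).$$
The second term is $0$ if the pair is not detected, and at least $4$ if it is. This gives conditions (2) and (4) of definition \ref{family}, and the assumption of theorem \ref{criterion}.

We have $f(h,h')=-2$ exactly when $h$ and $h'$ lie in the same orbit and are not detected. They then belong to the same sets $\KK_\sigma$, and $d_\sigma(h,\cdot)=d_\sigma(h',\cdot)$. This gives (3).

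For a fixed $h_0\in\KK_\sigma$ we have $d_\sigma(h,h')=d_\sigma(h,h_0)d_\sigma(h_0,h')$. Hence $f$ is a finite sum of products $\alpha(h)\beta(h')$ of $\m R$-valued functions. This gives (1).
\end{proof}

\begin{cor}\label{graph}
A graph product $G$ of finitely many $\Z$-linear groups $G_s$ is $\Z$-linear.
\end{cor}
\begin{proof}
The group $G$ acts on a CAT(0) cube complex whose vertices are the cosets $gG_J$, for $J$ a clique of the defining graph \cite{Da}. Its edges of type $s$ are the inclusions $gG_J\subset gG_{J\cup\{s\}}$. The walls are the hyperplanes, and their orbits are the types. Edges of distinct types at a vertex span a square if and only if the types are adjacent, and edges of the same type never do.

Let $r_s:G\to G_s$ be the retraction. The element $r_s(g)$ depends only on the hyperplane $h$ dual to the above edge; denote it by $r_s(h)$. Then $r_s(h)^{-1}r_s(h')$ is a wall cocycle on the hyperplanes of type $s$.

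Osculating hyperplanes are dual to two edges with a common vertex that span no square. Either their types are distinct and non-adjacent, or they have the same type $s$ and distinct values of $r_s$. So proposition \ref{sum} applies. An element that preserves all half-spaces fixes the vertex $G_\emptyset=\{1\}$, and is therefore trivial.
\end{proof}

\section{On galleries}\label{galleries}

We return to the complexes of section \ref{prelim}. Subsections \ref{gates} to \ref{transversals} apply both to $X$ and to $\bar X$. Statements on limit sets concern only $\bar X$ and its Gromov boundary.

\subsection{Convexity and nearest points}\label{gates}\mbox{}

\begin{lem}\label{corners}
Let $Y$ be a gallery, let $R$ be a polygon which is not a polygon of $Y$, and let $\beta\gamma$ be a subpath of $\partial R$ with $\beta\subseteq Y$.
\begin{enumerate}
\item We have $|\beta|\leqslant|R|/3-8$.
\item If $\gamma$ is a geodesic, then $|\beta\gamma|<5|R|/6$.
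\item If $\gamma$ realizes the distance from its endpoint to $Y$, then $|\beta\gamma|<2|R|/3$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we may assume that $Y$ is not a single edge. Cover $\beta$ by a minimal number of pieces $R\cap R_j$, with $R_j$ a polygon of $Y$. Suppose that three or more are needed, and let $R_1,R_2,R_3$ be consecutive. By minimality, $R\cap R_1\cap R_3=\emptyset$.

The pieces $R_2\cap R_1$, $R_2\cap R$ and $R_2\cap R_3$ form an arc of length less than $|R_2|/2$. This arc contains at most one edge dual to the wall of $Y$. By (W2), the first and third pieces share that edge. The three pieces are then pairwise intersecting subintervals of an arc, so they have a common point, a contradiction. Hence two pieces cover $\beta$, which gives (1) and (2).

For (3), the complementary arc gives $|\gamma|\leqslant|R|-|\beta|-|\gamma|$, and we use (1).
\end{proof}

\begin{lem}\label{convex}
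Galleries are convex.
\end{lem}
\begin{proof}
Otherwise there is a non-trivial geodesic $\gamma$ which meets a gallery $Y$ exactly in its two endpoints. Join them by a shortest path $\beta$ of $Y$. The resulting closed path is cyclically reduced, and it does not bound a polygon by lemma \ref{corners}(2).

No weighted subpath lies in $\gamma$. None lies in $\beta$, by minimality and lemma \ref{corners}(1). So lemma \ref{green} provides two subpaths of weight $3$, with one interior corner each. This contradicts lemma \ref{corners}(2).
\end{proof}

In particular, a non-empty intersection of galleries is connected. Also, the stabilizer of a wall of $\bar X$ is quasiconvex, since it acts cocompactly on the carrier.

\begin{lem}\label{gate}
Let $Y$ and $Y'$ be galleries that meet, and let $z$ be a vertex of $Y'$. Then every vertex $y$ of $Y$ nearest to $z$ lies in $Y'$. Consequently, three pairwise intersecting galleries have a common vertex.
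\end{lem}
\begin{proof}
Suppose that $y\notin Y'$, and let $\gamma$ be a geodesic from $y$ to $z$. After shortening $\gamma$, we may assume that $z$ is its only vertex in $Y'$. Choose $p\in Y\cap Y'$ minimizing the sum of the distances to $y$ and $z$. Together with geodesics from $z$ to $p$ and from $p$ to $y$, which lie in $Y'$ and $Y$ respectively, $\gamma$ forms a cyclically reduced triangle. It does not bound a polygon, by lemma \ref{corners}(1) and (3).

Consider a weighted subpath with exactly one interior corner. If that corner is $y$, the weight is $1$ by lemma \ref{corners}(3). If it is $z$, the weight is at most $2$ by lemma \ref{corners}(2). If it is $p$, then the polygon does not belong to both galleries, by the choice of $p$, so the weight is again at most $2$. The total weight is thus at most $1+2+2$, or at most $3+2$ if some subpath has several interior corners. This contradicts lemma \ref{green}.

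For the last statement, take $z$ in two of the galleries and $y$ nearest to $z$ in the third.
\end{proof}

\subsection{Disjoint galleries}\mbox{}\medskip

Let $\gamma$ be a shortest path between disjoint galleries $Y$ and $Y'$. If a polygon $R$ contains $\gamma$, then comparison with the rest of $\partial R$ gives
\begin{equation}\label{both}
2|\gamma|+|R\cap Y|+|R\cap Y'|\leqslant|R|.
\end{equation}

\begin{lem}\label{diverge}
Disjoint galleries of $\bar X$ have disjoint limit sets.
\end{lem}
\begin{proof}
Otherwise $Y$ has vertices arbitrarily far from $\gamma$ and at bounded distance from $Y'$. So there is a path $\gamma'$, realizing the distance from a vertex of $Y$ to $Y'$, which meets $Y$ only at its origin and is so far from $\gamma$ that no polygon meets both. Join $\gamma$ and $\gamma'$ by geodesics in $Y$ and in $Y'$. This gives a cyclically reduced quadrilateral which does not bound a polygon.

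By lemma \ref{corners} and \eqref{both}, the two corners of $\gamma$ contribute weight at most $1+1$, or at most $2$ if they are interior to the same subpath. The two corners of $\gamma'$ contribute at most $2+1$, or at most $3$. This contradicts lemma \ref{green}.
\end{proof}

\begin{pro}\label{separate}
Two disjoint galleries $Y$ and $Y'$ are separated by a wall. In particular, the carriers of two osculating walls meet.
\end{pro}
\begin{proof}
Let $\gamma$ go from $y\in Y$ to $y'\in Y'$. By lemmas \ref{convex} and \ref{gate}, a gallery which meets $\gamma$ and $Y'$ intersects $\gamma$ in a terminal segment, and symmetrically for $Y$.

Let $e$ be an edge of $\gamma$, let $R$ be a polygon containing $e$, and let $e^*$ be the opposite edge. Let $B$ be the part of the wall of $e$ which starts at $e^*$ and lies beyond $R$. Let $\ell^-$ and $\ell^+$ be the lengths of the parts of $R\cap\gamma$ before and after $e$. We say that $(e,R)$ \emph{returns forwards} if $B$ is dual to an edge of $Y'$ or to an edge of $\gamma$ after $e$. We claim that in this case:
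\begin{itemize}
\item[(a)] if $R$ misses $Y'$, then $\ell^+>|R|/3$,
\item[(b)] if $R$ meets $Y'$, then $\ell^++|R\cap Y'|\geqslant|R|/2$, so that $\ell^+>|R|/6$.
\end{itemize}

In case (a), the gallery $R\cup N(B)$ contains a segment of $\gamma$ going forwards from $e$ to $N(B)$. Its first vertex in $N(B)$ lies in $R$, hence within $|R|/6-4$ of $e^*$ by (W2). This proves (a).

In case (b), $R$ contains $\gamma$ from $e$ onwards, so it suffices to show that $e^*\subseteq\gamma\cup Y'$. If not, $B$ is dual to an edge of $Y'$; let $e_1$ be such an edge, as near to $e^*$ along $B$ as possible. Let $R_1$ be the polygon preceding $e_1$ along $B$, and $e_0$ the edge opposite to $e_1$ in $R_1$. Then $R_1$ is not a polygon of $Y'$. The gallery from $e$ to $e_0$ meets both $R_1$ and $Y'$. By lemma \ref{gate}, the arc $R_1\cap Y'$, which contains $e_1$, meets a piece of $R_1$ containing $e_0$. This contradicts (X) and lemma \ref{corners}(1), and proves (b).

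Returning backwards is defined symmetrically. It suffices to find an edge $e$ of $\gamma$ such that no pair $(e,R')$ returns, for then $e$ is the only edge of $Y\cup\gamma\cup Y'$ dual to its wall. We may assume that some polygon $R$ occurs in a returning pair.

If $R$ meets both $Y$ and $Y'$, let $e$ be a middle edge of $\gamma$. By \eqref{both},
$$\ell^++|R\cap Y'|\leqslant\tfrac14|R|+\tfrac34|R\cap Y'|<|R|/2,$$
and symmetrically. So $(e,R)$ does not return.

Otherwise, say that $R$ misses $Y$. Since $|R\cap\gamma|>|R|/6$, we can choose $e$ in $R\cap\gamma$ with $\ell^-=|R|/6$. Then $(e,R)$ does not return backwards. If $R$ meets $Y'$, lemma \ref{corners}(3) gives $\ell^++|R\cap Y'|<|R|/2$. If it does not, then $|R|/3+1<|R\cap\gamma|\leqslant|R|/2$ by (a), so $|R|/6\leqslant\ell^+<|R|/3$. In neither case does $(e,R)$ return forwards.

With either choice of $e$, and on each side of $e$, the polygon $R$ contains at least $|R|/6$ edges of $\gamma$ or all the remaining ones. If $(e,R')$ returned for some $R'\neq R$, then $R\cap R'$ would have length at least $\min(|R|,|R'|)/6$, contrary to (X).

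Finally, a wall separating the carriers of two non-crossing walls provides a half-space strictly between their nested half-spaces.
\end{proof}

\subsection{Branches and transversals}\label{transversals}\mbox{}\medskip

Let $e$ be an edge of a polygon $R$. Remove from the wall of $e$ its open diameter in $R$. The component containing the midpoint of $e$ is the \emph{branch} $B(R,e)$. By (W2), its gallery meets $R$ in the union of $e$ and the pieces containing $e$. Its polygons have a \emph{depth} $1,2,\dots$, counted along the branch from $e$.

\begin{lem}\label{antipode}
Let $v$ be a vertex of $R$, and let $e$ be an edge of $R$ having the opposite vertex as an endpoint. Let $U$ be a gallery containing $v$, of which $R$ is not a polygon. Then $N(B(R,e))$ misses $U$.
\end{lem}
\begin{proof}
Otherwise, by lemma \ref{gate}, the arc $R\cap U$ would join $v$ to a vertex within $|R|/6$ of the opposite vertex. This contradicts lemma \ref{corners}(1).
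\end{proof}

Let $k$ be a wall with a chosen positive side, and orient its dual edges towards that side. Let $B\subseteq k$ be a branch and $R$ a polygon of $B$. Number the edges of $R$ cyclically from $0$. We start with the edge through which $B$ enters $R$, and follow its orientation.

The \emph{transversal} $t_R$ is the wall dual to the edges numbered $|R|/3$ and $5|R|/6$. Its branches from $R$ at these two edges are its \emph{first} and \emph{second} branches. We choose its positive side so that edge $|R|/3$ is traversed positively.

\begin{lem}\label{transversal}
\begin{enumerate}
\item The only polygon crossed by both $k$ and $t_R$ is $R$, and $N(k)$ and $N(t_R)$ have disjoint limit sets.
\item Let $R$ range over the polygons of $B$ of a given depth. The gallery of each first branch misses the galleries of all the other first branches and of all the second branches.
\end{enumerate}
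\end{lem}
\begin{proof}
(1) Call a polygon a \emph{neighbour} of $R$ on $k$ (resp. on $t_R$) if it is distinct from $R$ and shares with $R$ an edge dual to that wall. By (X), no polygon is a neighbour on both walls. From each neighbour, a branch continues away from $R$. Let $A$ be the union of the galleries of these finitely many branches; it misses $R$ by (W2). In view of lemma \ref{diverge}, it suffices to show that $A$ misses the connected complex $N(k)\cap N(t_R)$.

If not, take a shortest path in this complex from $R$ to $A$. Say that it ends in the gallery of the branch beyond the neighbour $R_1$ on $k$, the other case being the same. Its last edge lies in $R_1$ and in a neighbour $R'_1$ on $t_R$. By lemma \ref{gate}, $R\cap R_1\cap R'_1\ne\emptyset$. So two opposite edges of $R_1$ lie in a connected union of $R_1\cap R$, of $R_1\cap R_1'$, and of one more piece or edge. This contradicts (X).

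(2) By (1), the galleries of the first branches lie on the positive side of $k$, and those of the second branches lie on the negative side.

Let $R\neq R'$ have the same depth, and let $Z$ and $Z'$ be the galleries of their first branches. Let $U$ be the gallery along $k$ from $R$ to $R'$. Let $U_0$ (resp. $U_0'$) be the gallery obtained from $U$ by omitting $R$ (resp. $R'$). If $Z$ met $U_0$, lemma \ref{gate} would give a vertex of $R$ within $|R|/6-4$ of both edge $0$ and edge $|R|/3$, which is absurd. Likewise $Z'$ misses $U_0'$. As $U=U_0\cup U_0'$, we get $Z\cap Z'\cap U=\emptyset$. Lemma \ref{gate} then gives $Z\cap Z'=\emptyset$.
\end{proof}

\subsection{Comparison of $X$ and $\bar X$}\mbox{}\medskip

We denote images in $\bar X$ by a bar. By (W2) and (X), two polygons of a carrier that contain a vertex share an edge at this vertex. So the edges of a carrier at a given vertex are pairwise $2$-close.

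\begin{lem}\label{lift}
Let $h$ and $h'$ be walls of $X$ whose carriers contain a vertex $v$. If $\bar h$ equals (resp. crosses) $\bar h'$, then $h$ equals (resp. crosses) $ph'$ for some $p\in K_v$.
\end{lem}
\begin{proof}
The map $h\to\bar h$ is a covering of trees, hence an isomorphism. If two polygons of $X$ share an edge, then their intersection maps onto the intersection of their images, by (D). Together with (W2) in $\bar X$, this shows that $N(h)\to N(\bar h)$ is an isomorphism. The same holds for $h'$.

The complex $I=N(\bar h)\cap N(\bar h')$ is connected and contains an edge, so it contains an edge at $\bar v$. For a suitable $p\in K_v$, the lifts of $I$ to $N(h)$ and to $N(ph')$ agree on this edge. If they agree on an edge, then the two lifts of an adjacent edge are $4$-close, hence equal by (D). So the lifts agree on all of $I$. It remains to lift a common dual edge, or a common polygon.
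\end{proof}

\section{Linearity of small cancellation products}\label{cocycles}

This section proves the following.

\begin{thm}\label{main}
Let $G$ be a $C'(1/6)$ small cancellation product of finitely generated groups $P_1,\dots,P_k$.
\begin{enumerate}
\item If every $P_i$ is $\Z$-linear, then $G$ is $\Z$-linear.
\item If every $P_i$ is linear in characteristic zero, then $G$ is $\R$-linear.
\end{enumerate}
\end{thm}

Take $\m R_0=\Z$ in case (1) and $\m R_0=\R$ in case (2). Embed all the $P_i$ in one group $Q=\SL_n(\m R_0)$ with $n\geqslant3$. Then $Q$ is perfect. By Mal'cev's theorem the $P_i$ are residually finite, and we fix $\bar G$, $\bar X$ and $K$ as in subsection \ref{filling}.

\subsection{Labellings with prescribed defects}\mbox{}\medskip

A \emph{labelling} assigns to each oriented edge $e$ of $\bar X$ an element $\omega(e)\in Q$, opposite orientations receiving inverse elements. We extend it multiplicatively to paths.

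Fix a vertex $\bar v$, and let $Y$ be the union of one or two carriers containing $\bar v$. Orient the boundary of every polygon $R$ containing $\bar v$, and base it at $\bar v$. Fix elements $c_R\in Q$ for these polygons, with $c_R=1$ when $R$ is a polygon of $Y$. We call $\omega$ \emph{admissible} if it is trivial on the edges of $Y$ and
$$\omega(\partial R)=c_R\ \text{ if }\bar v\in R,\qquad \omega(\partial R)=1\ \text{ otherwise}.$$

\begin{pro}\label{absorb}
There are an admissible labelling $\omega$, distinct walls $t_1,\dots,t_s$ with chosen positive sides, and elements $a_1,\dots,a_s\in Q$, such that:
\begin{enumerate}
\item with finitely many exceptions, $\omega$ equals $a_i$ on the edges dual to $t_i$, and equals $1$ on the edges dual to none of the $t_i$,
\item $a_i=a_j$ whenever $t_i$ and $t_j$ cross infinitely many common polygons,
\item the carriers $N(t_i)$ miss $Y$.
\end{enumerate}
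\end{pro}
\begin{proof}
We modify an admissible labelling finitely many times. We keep track of a set of \emph{marked} edges, outside which the labelling is trivial. A branch $B$ has \emph{label} $c$ if its dual edges are marked and $\omega=c$ on all but finitely many of them. It is \emph{free} if, moreover, no point of its limit set is a limit of $Y$ or of marked edges not dual to $B$.

\smallskip
\emph{Starting point.} For each $R$ with $c_R\neq1$, choose an edge $e$ as in lemma \ref{antipode}, oriented along $\partial R$. Mark the edges dual to $B(R,e)$, and put $\omega=c_R$ on them. Apply lemma \ref{antipode} to the carriers forming $Y$ and to the galleries $R'\cup N(B(R',e'))$ of the other chosen branches. It shows that the galleries $N(B(R,e))$ miss $Y$ and miss one another. So $\omega$ is admissible, and these branches are free by lemma \ref{diverge}.

\smallskip
\emph{Grafting.} Let $B$ be a free branch with label $c$, and let $g_1,g_2\in Q$. By lemma \ref{transversal}(1), distinct polygons $R$ of $B$ have distinct transversals. As $\bar X$ is locally finite, the convex sets $N(t_R)$ leave every ball as the depth of $R$ grows. By hyperbolicity, they then accumulate only on the limit set of $B$.

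We can therefore choose a depth $m$ with two properties. First, for $R$ of depth $m$, the closure of $N(t_R)$ in $\bar X\cup\partial\bar X$ misses the closure of the union of $Y$ and the marked edges not dual to $B$. Second, in each polygon of depth at least $m$, the only marked edges are the two edges dual to $B$, and they carry the value $c$.

For every $R$ of depth $m$, mark the edges dual to $t_R$. Put $\omega=g_1$ on the first branch of $t_R$ and $\omega=g_2$ on the second. On the edges of $B$ beyond $R$, including the one through which $B$ leaves $R$, replace $c$ by
$$c'=g_2^{-1}cg_1.$$
We call this operation \emph{grafting $(g_1,g_2)$ on $B$}.

The product around a polygon of depth $m$ is now $cg_1c'^{-1}g_2^{-1}=1$. Any other polygon crossed by a new transversal had no marked edge before. By lemma \ref{transversal}(2), it is crossed only by first branches or only by second branches. Its labels are thus powers of a single element, with exponent sum zero. So the new labelling is admissible.

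By lemmas \ref{diverge} and \ref{transversal} and the choice of $m$, all previously free branches remain free, and the new first branches are free.

\smallskip
\emph{Removing a commutator.} Let $B$ be free with label $c$, and let $a,b\in Q$. Graft $(bab^{-1},a)$ on $B$. Then graft $(b,b)$ successively on each of the finitely many first branches just created; this changes their label to $a$. Each new wall now carries a constant value, $a$ or $b$, outside a finite set. The label of $B$ has become $a^{-1}cbab^{-1}$, which is conjugate to $c\,(bab^{-1}a^{-1})$.

If $c\ne1$, we can choose $a$ and $b$ so that this lowers the commutator length of the label. As $Q$ is perfect, finitely many such steps bring the labels of all the initial branches to $1$.

\smallskip
Let $t_1,\dots,t_s$ be all the transversals used. They satisfy (1) and (3). Those from the same graft have the same $a_i$. By the choice of depths and lemma \ref{transversal}(1), two from different grafts are distinct and cross at most one common polygon. This gives (2).
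\end{proof}

\subsection{Periodic labellings}\mbox{}

\begin{pro}\label{periodic}
There are a torsion-free finite index subgroup $\Gamma$ of $\bar G$ and a $\Gamma$-invariant labelling $\omega'$ such that:
\begin{enumerate}
\item $\omega'(\partial R)=c_R$ if $\bar v\in R$, and $\omega'(\partial R)=1$ if $R$ misses $\Gamma\bar v$,
\item $\omega'$ is trivial on $Y$,
\item no polygon contains two points of $\Gamma\bar v$,
\item if $\gamma\in\Gamma$ and $\gamma\bar v$ lies in one of the carriers forming $Y$, then $\gamma$ stabilizes the corresponding wall.
\end{enumerate}
\end{pro}
\begin{proof}
Start from proposition \ref{absorb}. Let $E$ be a finite set of edges containing the exceptional edges, the edges at $\bar v$, and the edges of every polygon crossed by two walls $t_i,t_j$ with $a_i\ne a_j$. Let $Y_0$ be the union of $E$ and of the polygons having an edge in $E$.

Apply lemma \ref{connected} to the following subcomplexes: $Y_0$ with the trivial group; each $N(t_i)$ with the stabilizer $H_i$ of the positive side of $t_i$; and the carriers forming $Y$ with the stabilizers of their walls.

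For the resulting group $\Gamma$, the translates of $Y_0$ are pairwise disjoint, which gives (3). Property (4) holds because $\bar v\in Y_0$. The walls $t_i$ lie in distinct $\Gamma$-orbits, and their stabilizers in $\Gamma$ preserve their sides. So we can define a $\Gamma$-invariant labelling $\omega'$ as follows. It equals $\omega$ on $E$. Outside $\Gamma E$, it equals $a_i$ on the edges dual to a translate of $t_i$, and $1$ on the other edges.

If $\gamma N(t_i)$ meets $Y_0$, then $\gamma\in H_i$. So $\omega'=\omega$ on $Y_0$, and (1) holds for the polygons having an edge in $\Gamma E$.

Let $R$ be any other polygon, and suppose that it is crossed by $\gamma t_i$ and $\gamma't_j$. Then $\gamma^{-1}\gamma'\in(\Gamma\cap H_i)(\Gamma\cap H_j)$, so some $\Gamma$-translate of $R$ is crossed by $t_i$ and $t_j$. By the choice of $E$, we get $a_i=a_j$. Hence $\omega'(\partial R)=1$.

Finally, let $N(\bar h)$ be one of the carriers forming $Y$. It misses every $\gamma N(t_i)$, since otherwise it would meet $N(t_i)$. If it meets $\gamma Y_0$, then $\gamma$ stabilizes it. As $\omega$ is trivial on $Y$, this proves (2).
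\end{proof}

\subsection{The cocycles}\mbox{}

\begin{pro}\label{cocycle}
Let $h$ and $h'$ be equal or crossing walls of $X$ whose carriers contain a cone vertex $v$. There are a finite index subgroup $G_1$ of $G$ containing $K$, and a wall cocycle for $G_1$ which detects $(h,ph')$ for every $p\in K_v\setminus\{1\}$.
\end{pro}
\begin{proof}
Identify $K_v$ with a subgroup of $Q$. By convexity, $N(h)$ and $N(h')$ share an edge $\varepsilon_0$ at $v$. So the edges of $N(h)\cup N(h')$ at $v$ are pairwise $4$-close, and lie in distinct $K_v$-orbits by (D). Since $K_v$ acts freely on the edges at $v$, there is a map $\tau$ from the set of edges at $v$ to $K_v$ which satisfies $\tau(p\varepsilon)=p\tau(\varepsilon)$ and is trivial on the edges of $N(h)\cup N(h')$.

To the turn at $v$ from $\varepsilon$ to $\varepsilon'$ we give the label $\tau(\varepsilon)^{-1}\tau(\varepsilon')$. It is invariant under $K_v$. For a polygon $R$ of $\bar X$ containing $\bar v$, let $c_R$ be the inverse of the label of the turn made at $v$ by a lift of $\partial R$. It is trivial for the polygons of $Y=N(\bar h)\cup N(\bar h')$. Apply proposition \ref{periodic}, and let $G_1$ be the preimage of $\Gamma$ in $G$.

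The stabilizer of $v$ in $G_1$ is $K_v$, so the turn labels extend $G_1$-invariantly to the vertices of $G_1v$. Pull $\omega'$ back to $X$. To a path with endpoints $u,u'\notin G_1v$, associate the product of the labels of its edges and of its turns at $G_1v$, in order of occurrence. This product is unchanged by inserting a backtrack. It is trivial on the boundary of each polygon, by proposition \ref{periodic}(1) and (3). Since $X$ is simply connected, it depends only on the endpoints. We denote it by $d(u,u')$; it is $G_1$-invariant and satisfies $d(u,u')d(u',u'')=d(u,u'')$.

All edge labels in $N(h)$ are trivial. So are all turn labels. Indeed, if $gv\in N(h)$ with $g\in G_1$, then $g^{-1}h\in K_vh$ by proposition \ref{periodic}(4) and lemma \ref{lift}, so $\tau$ is constant on the edges of $N(g^{-1}h)$ at $v$. The same holds for $h'$.

For walls $k,k'$ in $\KK=G_1h\cup G_1h'$, we may therefore set $d(k,k')=d(u,u')$, for any vertices $u\in N(k)$ and $u'\in N(k')$ outside $G_1v$. Crossing walls have such a vertex in common, so this is a wall cocycle. Computing along the edges $\varepsilon_0$ and $p\varepsilon_0$ gives $d(h,ph')=p$.
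\end{proof}

\subsection{Proof of theorem \ref{main}}\mbox{}\medskip

There are finitely many $G$-orbits of triples $(v,h,h')$ as in proposition \ref{cocycle}. Indeed, the two carriers share an edge at $v$, and an edge lies in finitely many carriers. Choose a subgroup $G_1$ and a cocycle for one triple in each orbit.

There are also finitely many $\bar G$-orbits of pairs $(\bar h,\bar h')$ of walls of $\bar X$ whose carriers meet. Apply lemma \ref{connected} to representatives, and pass to the normal core. We get a finite index normal subgroup $\Gamma_0$ of $\bar G$ with the following property: for every such pair and every $\gamma\in\Gamma_0$, if $\bar h$ equals (resp. crosses) $\gamma\bar h'$, then $\bar h$ equals (resp. crosses) $\bar h'$.

Let $G'$ be a finite index normal subgroup of $G$, contained in the preimage of $\Gamma_0$ and in all the chosen subgroups $G_1$. The $G$-translates of the chosen cocycles form a finite set of wall cocycles for $G'$. We check the assumptions of proposition \ref{sum} for $G'$.

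Crossing walls have crossing, hence distinct, images. So they lie in distinct $G'$-orbits, by the choice of $\Gamma_0$.

Now let $h$ and $h'$ osculate, and suppose that $h$ equals or crosses a $G'$-translate of $h'$. Their carriers share a vertex $v$ by proposition \ref{separate}. So $\bar h$ equals or crosses $\bar h'$. By lemma \ref{lift}, $h$ equals or crosses $h''=ph'$ for some $p\in K_v$. Since $h$ and $h'$ osculate, $p\neq1$, and $v$ is a cone vertex. The cocycle of the triple $(v,h,h'')$ detects $(h,p^{-1}h'')=(h,h')$.

Proposition \ref{sum} now gives a representation $G'\to\GL_N(\m R)$ whose kernel preserves every half-space. Let $g$ lie in this kernel. If $X$ has a polygon $R$, then $R$ is the only common polygon of two walls, by the argument of lemma \ref{transversal}(1). So $g$ preserves $R$, and fixes its vertices since these are pairwise separated by walls. If $X$ has no polygon, it is a tree and $g$ fixes every vertex. In both cases $g$ fixes an edge, so $g=1$.

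Thus $G'$ is $\m R$-linear, and so is the finitely generated group $G$. \qed

\begin{cor}
Let $P_1$ and $P_2$ be finitely generated $\Z$-linear (resp. $\R$-linear) groups. Let $w\in P_1*P_2$ be cyclically reduced, with $\ell\geqslant2$ syllables. Then the one-relator product $(P_1*P_2)/\langle\!\langle w^m\rangle\!\rangle$ is $\Z$-linear (resp. $\R$-linear) for every $m\geqslant10$.
\end{cor}
\begin{proof}
A word of period $\ell$ is determined by $\ell$ consecutive syllables. So a piece has at most $\ell-1$ syllables besides its first and last ones. Its length is thus at most $\ell+1<m\ell/6$.
\end{proof}

\subsection{Final remark on the method}\mbox{}\medskip

The proof gives no useful bound on the dimension, because of the finite index subgroups coming from lemma \ref{connected}. It uses an ordered ring, so it says nothing in positive characteristic. Finally, proposition \ref{sum} holds for any space with walls, but proposition \ref{absorb} relies on the walls being trees. I do not know whether theorem \ref{main} extends to all groups with linear peripheral subgroups that act relatively geometrically on a CAT(0) cube complex in the sense of \cite{EG}.

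\end{document}
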